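\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{definition}[subsubsection]{Definition}
\newenvironment{proof}{\medskip\noindent\emph{Proof.}}{\hfill$\square$\medbreak}
\newenvironment{remarks}{\bigskip\noindent\refstepcounter{subsubsection}%
\textbf{Remarks~\thesubsubsection}}{\bigbreak}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\begin{center}
\textbf{\large Frobenius splittings, permutation modules and the classification
of $F$-pure linear quotient singularities}
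\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 8mm

\section{Introduction.}

Let $k$ be a perfect field of characteristic $p>0$, let $V$ be a $k$-vector space of
finite dimension $n$, and let $G$ be a finite subgroup of $\GL(V)$. Put $S=\Sym V$ and
$R=S^G$. We call $G$ {\it small} if it contains no pseudo-reflection, that is, no $g$
for which $g-1$ has rank one. This means that $\Spec S\to\Spec R$ is \'etale in
codimension one.

When the order of $G$ is prime to $p$, the ring $R$ is a direct summand of $S$, and its
singularities are well understood. It is Cohen--Macaulay and strongly $F$-regular, and
it lifts to characteristic zero together with its Frobenius.

Suppose now that $G$ is small and that $p$ divides its order. By results of Broer
\cite{Broer} and Yasuda \cite{Y1}, the ring $R$ is then never $F$-regular. It may still
be {\it $F$-pure}, which means here that $R^p$ is a direct summand of the $R^p$-module
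$R$. Glassbrenner observed that the invariants of a group of permutations of the
variables are always $F$-pure (see \cite{Gl} and the introduction of \cite{Si}). Singh
\cite{Si} showed that modular rings of invariants need not be $F$-pure, and Yasuda
\cite{Y2} found quotients by $\mathbb Z/p$ which are not even log canonical. Other
properties of the Frobenius of $R$ have been studied in \cite{Ha} and \cite{HS}. To our
knowledge, the problem of determining the representations for which $R$ is $F$-pure has
remained open.

We solve this problem for all small groups. Recall that $V$ is a {\it $p$-permutation
module}, or trivial source module, if it has a basis which is permuted by a Sylow
$p$-subgroup of $G$. Our main result (theorem \ref{thm.main}) says:

\medskip
{\it For a small group $G$, the ring $S^G$ is $F$-pure if and only if $V$ is a
$p$-permutation module. This holds if and only if $S^G$ lifts to the ring of Witt
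vectors $W(k)$ together with its Frobenius.}

\medskip
In particular, for small $p$-groups there are no $F$-pure examples other than the
permutation representations. The proof uses only the part of degree $p$ of a Frobenius
splitting of $S$ which commutes with $G$. We use it to take a ``$p$-th root'' of the
product of $p$ conjugates of a vector. This operation has two properties:

\smallskip
i) modulo transfers it is linear, and so it produces invariant linear forms on $V$;

ii) it lifts vectors which are invariant modulo transfers to invariant vectors.

\smallskip\noindent
Together they allow us to split off one transitive permutation module after another.

The tools from representation theory are classical. The description of $p$-permutation
modules by Brauer quotients is due to Brou\'e \cite{Broue}, and the formula for the norm
of a sum goes back at least to Evens \cite{Ev}. We prove everything that we need from
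these theories.

\bigskip
{\it Remark}: It is conjectured that every normal projective $F$-split variety lifts to
$W(k)$. This is known for surfaces \cite{BBKW}, and for strict Calabi--Yau varieties
whose dimension is small with respect to $p$ \cite{Ta}. We obtain it for the quotients of
projective spaces, of any dimension, by finite groups acting freely in codimension one.
The lifting of Frobenius modulo $p^2$ for linearly reductive quotient singularities was
established by Zdanowicz \cite{Zd}; our theorem decides this question for the wild linear
quotients by small groups.

For groups containing pseudo-reflections we determine when $S$ has a $G$-invariant
splitting, but we do not determine when $S^G$ is $F$-pure. The two questions are then
different, see remark \ref{rem.examples} (4).

\bigskip
The plan is the following. In section 2 we define Frobenius retractions of a
representation and establish the properties i) and ii). In section 3 we classify the
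representations which admit such a retraction. In section 4 we explain how retractions
arise from splittings of varieties and of their quotients. Section 5 contains the main
theorem and its consequences for rings of invariants, and section 6 the applications to
projective varieties.

\section{Frobenius retractions, Brauer quotients, and norms.}

Throughout, $k$ is a perfect field of characteristic $p$, groups are finite, and
$kG$-modules have finite dimension. In sections 2 and 3 the action need not be faithful.

\subsection{\it Frobenius retractions}

\begin{definition}
A Frobenius retraction of a $kG$-module $V$ is an additive and $G$-equivariant map
$$\sigma:\Sym^pV\longrightarrow V$$
such that $\sigma(c^pf)=c\,\sigma(f)$ and $\sigma(v^p)=v$ for all $c\in k$,
$f\in\Sym^pV$ and $v\in V$.
\end{definition}

Since $k$ is perfect, the elements $v^p$ form a submodule of $\Sym^pV$, the Frobenius
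twist of $V$. The map $f\mapsto\sigma(f)^p$ is a $k$-linear projection onto it. Hence a
Frobenius retraction is the same as a $G$-stable complement of this submodule.

\begin{lemma}\label{lem.summand}
(a) Every permutation module has a Frobenius retraction.

\smallskip
(b) If $V$ has a Frobenius retraction, then so does every direct summand of $V$.
\end{lemma}

\begin{proof}
(a) Let $(x_\omega)$ be a basis which is permuted by $G$. Put
$\sigma(f)=\sum_\omega c_\omega^{1/p}x_\omega$, where $c_\omega$ is the coefficient of
$x_\omega^p$ in $f$.

(b) If $\iota:V'\to V$ and $\rho:V\to V'$ are morphisms with $\rho\iota=\mathrm{id}$,
take $\rho\circ\sigma\circ\Sym^p\iota$.
\end{proof}

\subsection{\it Transfers and Brauer quotients}

In the rest of this section, $G$ is a $p$-group. Let $V$ be a $kG$-module. For subgroups
$L\subseteq H$ of $G$ we have the transfer
$$\Tr_L^H:V^L\longrightarrow V^H,\qquad v\longmapsto\sum_{hL\in H/L}hv\,.$$
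Put
$$T_H(V)=\sum_{L\subsetneq H}\Tr_L^H(V^L)\qquad\mbox{and}\qquad V(H)=V^H/T_H(V)\,.$$
The space $V(H)$ is the {\it Brauer quotient} of $V$ at $H$. We write
$\br_H:V^H\to V(H)$ for the projection. The normalizer of $H$ acts on $V(H)$, and $H$
itself acts trivially. For the trivial subgroup we have $V(1)=V$. An additive equivariant
map $V\to V'$ sends $T_H(V)$ into $T_H(V')$.

\begin{lemma}\label{lem.orbits}
Let $\Omega$ be a finite $H$-set, and let $\omega\mapsto v_\omega$ be an $H$-equivariant
map from $\Omega$ to $V$. Then
$$\sum_{\omega\in\Omega}v_\omega\ \equiv\ \sum_{\omega\in\Omega^H}v_\omega
\pmod{T_H(V)}\,.$$
\end{lemma}

\begin{proof}
If $\omega$ has stabilizer $L$, the sum over its orbit is $\Tr_L^H(v_\omega)$.
\end{proof}

\begin{lemma}\label{lem.mackey}
(a) Let $H$ be a normal subgroup of $K\subseteq G$, let $L\subseteq K$, and let
$v\in V^L$. Then $\br_H(\Tr_L^Kv)$ equals $\Tr_L^K(\br_Hv)$ if $H\subseteq L$, and it is
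zero otherwise.

\smallskip
(b) Let $N$ be the normalizer of $H$ in $G$, and let $v\in V^H$. Then
$$\br_H(\Tr_H^Gv)=\Tr_H^N(\br_Hv)\,.$$
\end{lemma}

\begin{proof}
We apply lemma \ref{lem.orbits}. For (a) take $\Omega=K/L$. Since $H$ is normal in $K$,
it fixes every point of $\Omega$ if $H\subseteq L$, and no point otherwise. For (b) take
$\Omega=G/H$, whose set of $H$-fixed points is $N/H$.
\end{proof}

\subsection{\it The $p$-th root of the norm}

Now assume that $V$ is equipped with a Frobenius retraction $\sigma$. Let
$K\subset L$ be subgroups of $G$, with $K$ normal of index $p$ in $L$. We define
$$n_K^L:V^K\longrightarrow V^L,\qquad
n_K^L(v)=\sigma\Big(\prod_{gK\in L/K}gv\Big)\,.$$
The product is an $L$-invariant element of $\Sym^pV$, so the value does lie in $V^L$.
The following is immediate from the definition: $n_K^L(cv)=c\,n_K^L(v)$ for $c\in k$;
$n_K^L(v)=v$ for $v\in V^L$; and $n_K^L$ commutes with every element of $G$ which
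normalizes both $K$ and $L$. In general $n_K^L$ is not additive.

\begin{lemma}\label{lem.norm}
The map $n_K^L$ induces a $k$-linear map $V(K)\to V(L)$.
\end{lemma}

\begin{proof}
For $v,w\in V^K$ we have
$$\prod_{gK\in L/K}g(v+w)=\sum_{A\subseteq L/K}\ \prod_{gK\in A}gv\ \prod_{gK\notin A}gw\,.$$
The group $L$ acts on the set of subsets $A$, and the summand depends equivariantly on
$A$. The only $L$-stable subsets are $L/K$ and $\emptyset$. By lemma \ref{lem.orbits},
the sum is congruent to $\prod gv+\prod gw$ modulo $T_L(\Sym^pV)$. Applying $\sigma$, we
see that $\br_L\circ\,n_K^L:V^K\to V(L)$ is additive, hence $k$-linear.

It remains to show that this map kills $v=\Tr_Q^K(u)$ for $Q\subsetneq K$ and
$u\in V^Q$. For a coset $gK$, the vector $gv$ is the sum of the $hu$, where $hQ$ runs
through the fibre of $L/Q\to L/K$ over $gK$. Therefore
$$\prod_{gK\in L/K}gv=\sum_{A}\ \prod_{hQ\in A}hu\,,$$
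where now $A$ runs through the subsets of $L/Q$ which map bijectively to $L/K$. Such a
subset has $p$ elements, whereas $L/Q$ is a transitive $L$-set with more than $p$
elements. So no $A$ is $L$-stable. By lemma \ref{lem.orbits} the product lies in
$T_L(\Sym^pV)$, and its image under $\sigma$ lies in $T_L(V)$.
\end{proof}

We can now prove the two properties announced in the introduction.

\begin{proposition}\label{prop.forms}
For every subgroup $H$ of $G$ there is a $k$-linear map
$$\nu_H:V\longrightarrow V(H)$$
which extends $\br_H$ and satisfies $\nu_H(hv)=\nu_H(v)$ for all $h\in H$ and $v\in V$.
\end{proposition}

\begin{proof}
Since $H$ is a $p$-group, there is a chain
$1=H_0\subset H_1\subset\ldots\subset H_r=H$ of normal subgroups of $H$ with successive
indices $p$. Let $\nu_H$ be the composition
$$V=V(H_0)\longrightarrow V(H_1)\longrightarrow\ldots\longrightarrow V(H_r)=V(H)$$
of the maps of lemma \ref{lem.norm}. Each of them is $H$-equivariant, and $H$ acts
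trivially on the last term. For $v\in V^H$, each of them sends the class of $v$ to the
class of $v$.
\end{proof}

\begin{proposition}\label{prop.lift}
Let $H$ be a normal subgroup of $K\subseteq G$. Then the map
$\br_H:V^K\to V(H)^K$ is surjective.
\end{proposition}

\begin{proof}
Choose a chain $H=K_0\subset K_1\subset\ldots\subset K_r=K$ of normal subgroups of $K$
with successive indices $p$. Let $w\in V(H)^K$. We show by induction on $i$ that $w$ is
the class of a $K_i$-invariant vector. For $i=0$ there is nothing to prove.

Assume that $w=\br_H(v)$ with $v\in V^{K_{i-1}}$. For $g\in K_i$ we have $gv\in V^H$ and
$\br_H(gv)=gw=w$, so that $gv-v\in T_H(V)$. It follows that
$$\prod_{gK_{i-1}\in K_i/K_{i-1}}gv\ -\ v^p$$
is a sum of products $t\,u_2\cdots u_p$ with $t\in T_H(V)$ and $u_j\in V^H$. Such a
product lies in $T_H(\Sym^pV)$, because
$\Tr_L^H(u)\,u_2\cdots u_p=\Tr_L^H(u\,u_2\cdots u_p)$. Applying $\sigma$, we get
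$$n_{K_{i-1}}^{K_i}(v)\equiv v\pmod{T_H(V)}\,,$$
and the left hand side is $K_i$-invariant.
\end{proof}

\section{Modules with a Frobenius retraction.}

\subsection{\it The case of a $p$-group}

Let $G$ be a $p$-group. We shall use twice that a non-zero representation of a $p$-group
in characteristic $p$ has a non-zero invariant vector.

\begin{lemma}\label{lem.maximal}
Let $V\neq0$ be a $kG$-module with a Frobenius retraction. Then there are a subgroup $H$,
a vector $v\in V^H$ and an $H$-invariant linear form $\lambda$ on $V$ such that
$\lambda(\Tr_H^Gv)=1$.
\end{lemma}

\begin{proof}
Since $V(1)=V\neq0$, there is a subgroup $H$ which is maximal among those with
$V(H)\neq0$. Let $N$ be its normalizer, and put $M=V(H)$. We claim that
$$M^K=\Tr_H^K(M)\qquad\mbox{for all subgroups $K$ with } H\subseteq K\subseteq N\,.$$
We use induction on the order of $K$, the case $K=H$ being trivial. If $K\neq H$, then
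$V(K)=0$ by the choice of $H$, that is, $V^K=T_K(V)$. By proposition \ref{prop.lift} and
lemma \ref{lem.mackey} (a) we obtain
$$M^K=\br_H\big(T_K(V)\big)\subseteq\sum_{H\subseteq L\subsetneq K}\Tr_L^K(M^L)\,.$$
By the induction hypothesis and the transitivity of transfers, the right hand side is
$\Tr_H^K(M)$. This proves the claim, the other inclusion being clear.

Since $M^N\neq0$, there is a $v\in V^H$ with $\Tr_H^N(\br_Hv)\neq0$. Choose a linear form
$\mu$ on $M$ which takes the value $1$ on this element, and put
$\lambda=\mu\circ\nu_H$, with $\nu_H$ as in proposition \ref{prop.forms}. Then $\lambda$
is $H$-invariant, and lemma \ref{lem.mackey} (b) gives
$$\lambda(\Tr_H^Gv)=\mu\big(\br_H(\Tr_H^Gv)\big)=\mu\big(\Tr_H^N(\br_Hv)\big)=1\,.$$
\end{proof}

\begin{theorem}\label{thm.pgroup}
Let $G$ be a $p$-group. A $kG$-module has a Frobenius retraction if and only if it is a
permutation module.
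\end{theorem}

\begin{proof}
One direction is lemma \ref{lem.summand} (a). For the other we use induction on the
dimension. Let $V\neq0$ have a Frobenius retraction, and let $H$, $v$ and $\lambda$ be as
in lemma \ref{lem.maximal}. Define morphisms of $kG$-modules
$$i:k[G/H]\longrightarrow V,\qquad [gH]\longmapsto gv\,,$$
$$j:V\longrightarrow k[G/H],\qquad x\longmapsto\sum_{gH\in G/H}\lambda(g^{-1}x)\,[gH]\,.$$
They are well defined because $v$ and $\lambda$ are $H$-invariant. The space of
$G$-invariants of $k[G/H]$ is the line spanned by $s=\sum[gH]$. We have
$i(s)=\Tr_H^Gv$, and this vector is $G$-invariant, so that $ji(s)=s$. Hence the kernel of
$ji$ has no non-zero invariant vector, and therefore it is zero. Thus $ji$ is an
automorphism, and
$$V\cong k[G/H]\oplus\ker j\,.$$
By lemma \ref{lem.summand} (b), the induction hypothesis applies to $\ker j$.
\end{proof}

\subsection{\it Arbitrary finite groups}

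The equivalence of (a) and (b) in the following statement is well known \cite{Broue};
here it is a by-product.

\begin{corollary}\label{cor.pperm}
Let $G$ be a finite group with Sylow $p$-subgroup $P$. For a $kG$-module $V$ the
following conditions are equivalent.

\smallskip (a) $V$ is a $p$-permutation module, i.e., it has a basis permuted by $P$.

\smallskip (b) $V$ is a direct summand of a permutation $kG$-module.

\smallskip (c) $V$ has a Frobenius retraction.
\end{corollary}

\begin{proof}
If (a) holds, then $kG\otimes_{kP}V$ is a permutation module. The composition of
$v\mapsto\sum_{gP}g\otimes g^{-1}v$ with the multiplication $kG\otimes_{kP}V\to V$ is
the multiplication by $[G:P]$, which is invertible. This gives (b). By lemma
\ref{lem.summand}, (b) implies (c). Finally (c) implies (a) by theorem \ref{thm.pgroup},
applied to $P$.
\end{proof}

\section{Invariant splittings of varieties.}

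\subsection{\it Sections of line bundles}

A {\it splitting} of a $k$-scheme $Y$ is an additive morphism of sheaves
$\sigma:\mathcal O_Y\to\mathcal O_Y$ with $\sigma(a^pb)=a\,\sigma(b)$ and $\sigma(1)=1$.
The scheme is {\it $F$-split} if it has a splitting. We use the same terms for
$k$-algebras. A $k$-algebra of finite type is $F$-pure if and only if it is $F$-split. If
a group acts on $Y$ by $k$-automorphisms, we call a splitting {\it invariant} if it
commutes with the action.

\begin{theorem}\label{thm.sections}
Let a finite group $G$ act on a proper $k$-scheme $Y$ which has an invariant splitting.
Then $H^0(Y,\mathcal L)$ is a $p$-permutation module for every $G$-linearized line bundle
$\mathcal L$.
\end{theorem}

\begin{proof}
For a local generator $e$ of $\mathcal L$, send $a\,e^{\otimes p}$ to $\sigma(a)\,e$. If
$e$ is replaced by $ue$, then $a$ is replaced by $u^{-p}a$, and the result does not
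change. We obtain an additive equivariant morphism
$\mathcal L^{\otimes p}\to\mathcal L$, which sends $s^{\otimes p}$ to $s$ for every local
section $s$. The composition
$$\Sym^pH^0(Y,\mathcal L)\longrightarrow H^0(Y,\mathcal L^{\otimes p})
\longrightarrow H^0(Y,\mathcal L)$$
is a Frobenius retraction, and corollary \ref{cor.pperm} applies.
\end{proof}

\subsection{\it Quotients which are \'etale in codimension one}

The next statement is standard; see \cite{ST} for much more general results on the
extension of splittings. We include the argument.

\begin{proposition}\label{prop.extend}
Let a finite group $G$ act faithfully on a normal integral quasi-projective $k$-scheme
$Y$. Assume that the inertia group of every point of codimension one is trivial. Then
$Y/G$ is $F$-split if and only if $Y$ has an invariant splitting.
\end{proposition}

\begin{proof}
An invariant splitting preserves the invariant functions, and so it splits $Y/G$.

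Conversely let $\tau$ be a splitting of $Y/G$. Let $E$ and $E'$ be the function fields of
$Y/G$ and $Y$. Since $E'/E$ is finite and separable, the multiplication
$E'^{\,p}\otimes_{E^p}E\to E'$ is an isomorphism. Hence the formula
$$\sigma(b^pa)=b\,\tau(a)\qquad(a\in E,\ b\in E')$$
defines a splitting of $E'$, and the formula shows that $\sigma$ commutes with $G$.

Let $\Spec A\subseteq Y/G$ be a non-empty affine open subscheme, with inverse image
$\Spec B$. Let $\mathfrak p$ be a prime of height one of $A$. By the hypothesis on the
inertia groups, $B_{\mathfrak p}=B\otimes_AA_{\mathfrak p}$ is finite \'etale over
$A_{\mathfrak p}$. Its relative Frobenius is therefore an isomorphism, so every element
of $B_{\mathfrak p}$ is a sum of products $b^pa$ with $b\in B_{\mathfrak p}$ and
$a\in A_{\mathfrak p}$. Thus $\sigma(B_{\mathfrak p})\subseteq B_{\mathfrak p}$. By
normality, $B$ is the intersection of the $B_{\mathfrak p}$. Hence $\sigma$ preserves
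$B$, and it defines an invariant splitting of $Y$.
\end{proof}

\section{Rings of invariants.}

Let $W=W(k)$ and $W_2=W/p^2$. A {\it lifting of Frobenius} on a $W$-algebra is a ring
endomorphism which is semi-linear for the Frobenius of $W$ and which induces the $p$-th
power map modulo $p$.

\subsection{\it Lifting to the Witt vectors}

\begin{proposition}\label{prop.witt}
Let $V$ be a $p$-permutation $kG$-module, and let $S=\Sym V$.

\smallskip (a) The ring $S$ has an invariant splitting which sends $S_{pd}$ to $S_d$ for
all $d$.

\smallskip (b) There is a $WG$-module $\tilde V$, free of finite rank over $W$, with
$\tilde V/p=V$, such that for $\tilde S=\Sym_W\tilde V$ the natural map
$\tilde S^G/p\to S^G$ is an isomorphism.

\smallskip (c) The ring $\tilde S^G$ is a flat graded $W$-algebra of finite type, and it
has a lifting of Frobenius.
\end{proposition}

\begin{proof}
By corollary \ref{cor.pperm}, $V$ is the image of an equivariant idempotent on a
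permutation module $k[\Omega]$. Over $k$ as well as over $W$, the equivariant
endomorphisms of this permutation module have a basis indexed by the orbits of $G$ on
$\Omega\times\Omega$. So the endomorphism ring over $k$ is the reduction of the one over
$W$. The latter is $p$-adically complete, and hence the idempotent lifts. Let $\tilde V$
be the image of the lifted idempotent. We obtain equivariant morphisms of graded
$W$-algebras
$$\tilde S\ \stackrel{\iota}{\longrightarrow}\ W[x_\omega\mid\omega\in\Omega]\
\stackrel{\rho}{\longrightarrow}\ \tilde S,\qquad\rho\iota=\mathrm{id}\,.$$
We use the same letters for their reductions modulo $p$.

(a) Let $\sigma_0$ be the splitting of $k[x_\omega]$ which sends $c\,m^p$ to $c^{1/p}m$
for every monomial $m$, and which kills the monomials that are not $p$-th powers. It is
invariant, and $\rho\sigma_0\iota$ is the required splitting.

(b) The orbit sums of monomials form a basis of the invariants of $W[x_\omega]$, and also
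of the invariants of $k[x_\omega]$. Hence $W[x_\omega]^G/p\to k[x_\omega]^G$ is an
isomorphism. The map in question is a retract of this one.

(c) The ring $\tilde S^G$ has no $p$-torsion, and it is of finite type by Noether's
theorem. Let $\varphi_0$ be the lifting of Frobenius on $W[x_\omega]$ with
$\varphi_0(x_\omega)=x_\omega^p$. Then $\rho\varphi_0\iota$ is an equivariant lifting of
Frobenius on $\tilde S$, and so it preserves $\tilde S^G$.
\end{proof}

\subsection{\it The classification}

Recall that a ring is {\it $F$-injective} if the Frobenius acts injectively on the local
cohomology modules of its local rings, with supports in the maximal ideal.

\begin{theorem}\label{thm.main}
Let $G$ be a finite subgroup of $\GL(V)$, let $S=\Sym V$ and $R=S^G$. Consider the
following conditions.

\smallskip (a) $V$ is a $p$-permutation module.

\smallskip (b) The submodule of $p$-th powers has a $G$-stable complement in $\Sym^pV$.

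\smallskip (c) $S$ has an invariant splitting.

\smallskip (d) $R$ is the reduction of a flat $W$-algebra of finite type with a lifting
of Frobenius.

\smallskip (e) $R$ is the reduction of a flat $W_2$-algebra with a lifting of Frobenius.

\smallskip (f) $R$ is $F$-pure.

\smallskip\noindent
Then (a), (b) and (c) are equivalent, and they imply the other conditions. If $G$ is
small, all six conditions are equivalent. If $G$ is small and contained in $\SL(V)$, for
example if $G$ is a small $p$-group, they are also equivalent to

\smallskip (g) $R$ is $F$-injective.
\end{theorem}

\begin{proof}
The conditions (a) and (b) are equivalent by corollary \ref{cor.pperm}, and (a) implies
(c) and (d) by proposition \ref{prop.witt}. If $\sigma$ is an invariant splitting of $S$,
then its restriction to $\Sym^pV$, followed by the projection of $S$ onto its part $V$ of
degree one, is a Frobenius retraction. So (c) implies (b). Clearly (d) implies (e).

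That (e) implies (f) is a general fact on normal varieties (\cite{MS}, \cite{BTLM}). We
recall the reason. Let $U$ be the smooth locus of $\Spec R$. The action of the lifting of
Frobenius on $1$-forms is divisible by $p$. The divided Frobenius maps $\Omega^1_U$ to
the closed forms in $F_*\Omega_U^1$, and it is a section of the Cartier operator. Its
highest exterior power is a section of the trace $F_*\omega_U\to\omega_U$. By duality we
get a splitting of $U$. It extends to $\Spec R$, because $R$ is normal and the complement
of $U$ has codimension at least two.

Now let $G$ be small. If $g$ lies in the inertia group of a prime $\mathfrak q$ of height
one of $S$, then $(g-1)V\subseteq\mathfrak q$. Since $\mathfrak q$ cannot contain two
independent linear forms, $g-1$ has rank at most one, and so $g=1$. Hence (f) implies (c)
by proposition \ref{prop.extend}.

It is clear that (f) implies (g). Conversely, assume that $G$ is small and contained in
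$\SL(V)$. The quotient map is \'etale in codimension one, so $\omega_R=(\omega_S)^G$. For
a basis $x_1,\ldots,x_n$ of $V$, the generator $dx_1\wedge\ldots\wedge dx_n$ of
$\omega_S$ is invariant, and hence $\omega_R\cong R$. We conclude as in \cite{Fe}. If (g)
holds, the trace $F_*\omega_R\to\omega_R$ is surjective by local duality. So there is an
$R$-linear map $t:F_*R\to R$ and an element $u$ with $t(u)=1$. Then $a\mapsto t(ua)$ is a
splitting.
\end{proof}

\subsection{\it Consequences for the singularities}

For simplicity we assume from now on that $k$ is algebraically closed. The theorem also
determines the $F$-pure locus of the quotient.

\begin{corollary}
Let $G\subset\GL(V)$ be small, and let $x$ be a closed point of $\Spec S$ with stabilizer
$G_x$. Then the local ring of $\Spec R$ at the image of $x$ is $F$-pure if and only if
$V$ is a $p$-permutation module for $G_x$.
\end{corollary}

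\begin{proof}
The morphism $\Spec S^{G_x}\to\Spec R$ is \'etale at the image of $x$, and $F$-purity
depends only on the completed local ring. So we may assume that $G=G_x$. The translation
by $x$ then commutes with $G$, and we may assume that $x$ is the origin. The $F$-pure
locus of $\Spec R$ is open and stable under homotheties. Hence it contains the image of
the origin if and only if it is all of $\Spec R$, and theorem \ref{thm.main} applies.
\end{proof}

For part (c) of the next statement we use the following theorem of Yasuda \cite{Y3}: in
every characteristic, the quotient of an affine space by a group of permutations of the
coordinates has canonical singularities.

\begin{corollary}
Let $G\subset\GL(V)$ be small, let $n=\dim V$, and assume that $R$ is $F$-pure.

\smallskip (a) The Sylow $p$-subgroups of $G$ embed into the symmetric group on $n$
letters. In particular, if $p>n$, then the order of $G$ is prime to $p$.

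\smallskip (b) The group $G$ lifts to a subgroup of $\GL_n(W)$, and for a suitable
lifting $g\mapsto\tilde g$ the Hilbert series of $R$ is given by Molien's formula
$$\sum_{d\geq0}\dim(R_d)\,t^d=\frac1{|G|}\sum_{g\in G}\frac1{\det(1-t\tilde g)}\,.$$

\smallskip (c) The variety $X=\Spec R$ has log terminal singularities.
\end{corollary}

\begin{proof}
By theorem \ref{thm.main}, a Sylow $p$-subgroup $P$ permutes a basis of $V$, and it does
so faithfully. This gives (a). By proposition \ref{prop.witt}, $R$ has the same Hilbert
series as $\tilde S^G[1/p]$, to which Molien's theorem applies. This gives (b).

For (c) put $X'=\Spec S^P$. It has canonical singularities by Yasuda's theorem. The
finite morphism $X'\to X$ is \'etale in codimension one, and its degree $[G:P]$ is prime
to $p$. The divisor $K_X$ is $\mathbb Q$-Cartier, since a tensor power of the volume form
is invariant, and its pull-back is $K_{X'}$. Let $v$ be a divisorial valuation over $X$.
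Let $v_i$ be its extensions to the function field of $X'$, with ramification indices
$e_i$ and residue degrees $f_i$. The field extension is separable, so
$\sum e_if_i=[G:P]$. Hence some $e_if_i$ is prime to $p$. For this $i$ the ramification
is tame and the residue extension is separable, so the different has exponent $e_i-1$.
The ramification formula shows that the log discrepancy of $v_i$ is $e_i$ times that of
$v$. The former is positive, and hence so is the latter.
\end{proof}

For the invariants of several vectors we need no hypothesis on the group.

\begin{corollary}\label{cor.vectors}
Let $G$ be any finite subgroup of $\GL(V)$, and let $m\geq2$. Then
$(\Sym V^{\oplus m})^G$ is $F$-pure if and only if $V$ is a $p$-permutation module.
\end{corollary}

\begin{proof}
The rank of $g-1$ on $V^{\oplus m}$ is divisible by $m$, so $G$ is small in
$\GL(V^{\oplus m})$. By corollary \ref{cor.pperm} (b), $V^{\oplus m}$ is a
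$p$-permutation module if and only if $V$ is one.
\end{proof}

\begin{remarks}\label{rem.examples}
(1) Let $G$ be a small cyclic $p$-group. Then $S^G$ is $F$-pure if and only if the size
of every Jordan block of a generator is a power of $p$ (including $p^0=1$).

\smallskip
(2) Let $G=\SL_n(\mathbb F_q)$, with $q=p^r$ and $n\geq2$, act on $m\geq2$ copies of its
natural module. Then the ring of invariants is $F$-pure if and only if $n=q=2$. Indeed, a
Sylow $p$-subgroup has order $q^{n(n-1)/2}$. If it permutes a basis of the natural
module, this number divides $n!$, whence $rn(n-1)/2\leq(n-1)/(p-1)$, and so $n=q=2$. In
that case the Sylow subgroup does exchange two basis vectors.

\smallskip
(3) There is no criterion for $F$-purity in terms of the cyclic subgroups of $G$. Let
$p=2$, and let $G=(\mathbb F_4,+)$ act on $k^2$ by unipotent upper triangular matrices.
Every proper subgroup permutes a basis, but $G$ does not, since it has order $4$ and acts
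faithfully. By corollary \ref{cor.vectors}, the invariants of two vectors form an
$F$-pure ring for every proper subgroup, but not for $G$.

\smallskip
(4) The implication from (f) to (a) in theorem \ref{thm.main} fails if pseudo-reflections
are allowed. For $p>2$, the invariants of $(x,y)\mapsto(x,y+x)$ form the polynomial ring
$k[x,y^p-x^{p-1}y]$, although no basis is permuted. The theorem says that no splitting of
this ring extends to $k[x,y]$.
\end{remarks}

\section{Projective varieties.}

\subsection{\it Quotients of projective spaces}

Let $\mathbb P=\Proj S$, and let $G$ be a finite subgroup of $\PGL(V)$. Let $\hat G$ be
the group of the elements of $\SL(V)$ whose class lies in $G$. It is a central extension
of $G$ by a finite group of order prime to $p$, and $\mathbb P/G=\Proj S^{\hat G}$.

\begin{corollary}
Assume that no element of $G$ other than $1$ fixes a hyperplane of $\mathbb P$ pointwise.
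Then $\mathbb P/G$ is $F$-split if and only if $V$ is a $p$-permutation module for
$\hat G$. In this case $\mathbb P/G$ is the special fibre of a flat projective scheme
over $W$.
\end{corollary}

\begin{proof}
The fixed locus of a projective transformation is a finite union of linear subspaces, so
the hypothesis of proposition \ref{prop.extend} is satisfied. If $\mathbb P/G$ is
$F$-split, then $\mathbb P$ has an invariant splitting. By theorem \ref{thm.sections},
$V=H^0(\mathbb P,\mathcal O(1))$ is then a $p$-permutation module for $\hat G$.

Conversely, assume the latter. The splitting of proposition \ref{prop.witt} (a) induces
an invariant splitting of $\mathbb P$, by the rule $f/s^p\mapsto\sigma(f)/s$ for
$s\in S_d$ and $f\in S_{pd}$. Hence $\mathbb P/G$ is $F$-split. By proposition
\ref{prop.witt} (b) and (c), $\Proj\tilde S^{\hat G}$ is the required lifting.
\end{proof}

\subsection{\it Varieties with trivial canonical class}

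If the canonical class is trivial, the invariance of the splitting is automatic.

\begin{corollary}
Let $Y$ be a normal integral projective $F$-split variety with $K_Y\sim0$.

\smallskip (a) For every finite group $G$ acting on $Y$ and every $G$-linearized line
bundle $\mathcal L$, the space $H^0(Y,\mathcal L)$ is a $p$-permutation module.

\smallskip (b) Let $Y\subset\mathbb P^N$ be embedded by a complete linear system. Then
every finite $p$-subgroup of $\PGL_{N+1}(k)$ which preserves $Y$ is conjugate to a group
of permutations of the coordinates.
\end{corollary}

\begin{proof}
By duality, $\mathrm{Hom}(F_*\mathcal O_Y,\mathcal O_Y)$ is identified with
$H^0(Y,\mathcal O_Y((1-p)K_Y))$, which has dimension one. So the condition $\sigma(1)=1$
determines the splitting, and it commutes with all automorphisms of $Y$. Now (a) follows
from theorem \ref{thm.sections}. For (b), let $P$ be a Sylow $p$-subgroup of the inverse
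image of the given group in $\SL_{N+1}(k)$. It maps isomorphically onto the given group,
and by (a) it permutes a basis of
$H^0(Y,\mathcal O(1))=H^0(\mathbb P^N,\mathcal O(1))$.
\end{proof}

\end{document}
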